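# A Lower Bound Theorem for Algebraic Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Castelnuovo's inequalities, and the classification of their extremal case, to reducible algebraic sets. Let $X\subset\mathbb P^r$ be a nondegenerate complex algebraic set of pure dimension $n\ge2$ and codimension $e$, minimal with the property $H^n(\mathcal O_X)\ne0$. We prove that $\deg X\ge ne+2$ and that $X$ lies on at most $\binom e2$ independent quadrics. For $n\ge 3$, the second bound is attained exactly when $X$ lies on a small algebraic set of dimension $n+1$. For irreducible $X$ this goes back to Castelnuovo and Harris. For unions of coordinate subspaces it is the Lower Bound Theorem of Barnette, Kalai and Fogelsanger.

The proof replaces the general position theorem by a formula for the general linear section of any equidimensional algebraic set. The same formula extends Laman's theorem to every dimension: it decides the generic rigidity in $\mathbb R^{n+1}$ of any Cohen–Macaulay simplicial complex of dimension $n$.

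---

Our schemes are closed subschemes of $\mathbb P^r$ over an algebraically closed field $k$. An *algebraic set* is a reduced scheme, and a *variety* is an irreducible algebraic set. A variety of degree $d$ and of codimension $e$ in its span satisfies $d\ge e+1$, and Del Pezzo and Bertini classified the varieties *of minimal degree*, for which equality holds. Eisenbud, Green, Hulek and Popescu [2004] carried this classification over to reducible sets, where it merges with Fröberg's theorem on chordal graphs.

The next chapter of the classical theory is Castelnuovo's. It rests on the fact that the points of a general linear section of a complex variety are in linearly general position, and this fails for reducible sets. In this paper we show that the conclusions survive in a sharp form, and that they too merge with a central theorem of combinatorics.

We first recall the terminology. A scheme is *small* if each finite linear section $Z$ of it spans a space of dimension $\deg Z-1$. A sequence $Y_1,\dots,Y_m$ is *linearly joined* if each $Y_i$ meets $Y_1\cup\dots\cup Y_{i-1}$ in the intersection of their two spans.

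**Theorem 0.1** (Eisenbud–Green–Hulek–Popescu [2004, Theorem 0.4 and Corollary 0.8]). *An algebraic set is small if and only if it is 2-regular, if and only if it is the union of a linearly joined sequence of varieties of minimal degree. If a scheme $Y$ is 2-regular, so is $Y_{\rm red}$.*

The two results that we shall unite can be stated in the same words.

**Theorem 0.2.** *Let $X\subset \mathbb P^r$ be nondegenerate, of dimension $n\ge2$, codimension $e$ and degree $d$. Suppose that $X$ is either*

(a) *a complex variety of positive geometric genus, or*

(b) *the union of the coordinate subspaces given by the facets of a pseudomanifold.*

*Then $d\ge ne+2$, and $X$ lies on at most $\binom e2$ independent quadrics.*

Case (a) follows from Castelnuovo [1889] and Harris [1981]. For $n\ge3$ the extremal varieties are divisors on varieties of minimal degree. Case (b) is the Lower Bound Theorem for facets and edges, and for $n\ge 3$ the extremal complexes are the stacked spheres. It is due to Barnette [1971, 1973] for polytopes, and was extended by Kalai [1987], Fogelsanger [1988] and Tay [1995]. See also Nevo [2008] and Cruickshank–Jackson–Tanigawa [2022]. These extensions use the rigidity of frameworks and argue inductively on the complex.

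Let $X$ be an algebraic set of pure dimension $n\ge1$. A *part* of $X$ is a union of some of its irreducible components. A *splitting* is an expression $X=X'\cup X''$ as a union of two nonempty parts with no common component. For $s\ge1$, we call $X$ *$s$-connected* if $H^n(\mathcal O_X(s-n))\neq0$ and, for every splitting, the restriction map
$$H^n(\mathcal O_X(s-n))\longrightarrow H^n(\mathcal O_{X'}(s-n))\oplus H^n(\mathcal O_{X''}(s-n))$$
has nonzero kernel. Any part $Z$ that is minimal with $H^n(\mathcal O_Z(s-n))\ne0$ is $s$-connected. The sets in Theorem 0.2 are $n$-connected, if in case (b) we take $k$ of characteristic 2.

Our main result requires the following hypothesis, which irreducible sets and unions of coordinate subspaces always satisfy:
$$\operatorname{char}k=0,\quad\text{or the scheme } X'\cap X''\text{ is reduced for every splitting.}\tag{$\dagger$}$$

**Theorem 0.3.** *Let $X\subset\mathbb P^r$ be a nondegenerate $s$-connected algebraic set of dimension $n$, codimension $e$ and degree $d$, satisfying $(\dagger)$, with $s\ge2$. Then*
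$$d\ge se+2\qquad\text{and}\qquad h^0(\mathcal I_X(2))\le\binom e2 .$$
*The first bound is attained if and only if $X$ is arithmetically Gorenstein with $h$-vector $(1,e,\dots,e,1)$, where $e$ occurs $s$ times. In that case the second bound is attained too. If $s\ge3$, the following are equivalent:*

(a) *$h^0(\mathcal I_X(2))=\binom e2$.*

(b) *$X$ lies on a small algebraic set of dimension $n+1$.*

(c) *The quadrics containing $X$ generate the ideal of $Y=Y_1\cup\dots\cup Y_m$, where $Y_1,\dots,Y_m$ is a linearly joined sequence of $(n+1)$-dimensional varieties of minimal degree, and each $Y_i$ with $i>1$ meets the union of its predecessors in an $n$-plane.*

The bounds are sharp for all $n,e,s$, as one sees from stacked $s$-spheres, cones over them, and their general linear sections. Neither the connectedness nor the reducedness can be omitted.

**Example 0.4.** Take two $(n+1)$-planes in $\mathbb P^{n+3}$ that meet in an $(n-1)$-plane $L$, and in each take an irreducible hypersurface of degree $s+2$ containing $L$. Both hypersurfaces are $s$-connected, and their union is connected in codimension 1. But it has $e=3$ and lies on four independent quadrics.

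Next let $A$ be the Gorenstein algebra with Hilbert function $(1,13,12,13,1)$ found by Stanley [1978]. The nonreduced threefold $\operatorname{Proj}A[x_0,\dots,x_3]$ is irreducible, with trivial dualizing sheaf and $e=13$. It has degree $40<41$ and lies on $79>78$ independent quadrics.

Our substitute for general position needs no connectedness and holds in every characteristic. For a nonempty part $Z$ put $e(Z)=\dim\operatorname{span}(Z)-n$, and define
$$c_X(t)=\min\Big\{\deg X_0+\sum_{i=1}^m\big(t\,e(X_i)+1\big)\Big\}.$$
The minimum is over all ways of distributing the components of $X$ among a possibly empty part $X_0$ and nonempty parts $X_1,\dots,X_m$, with $m\ge0$. For a variety this is Castelnuovo's function $\min(d,te+1)$.

**Theorem 0.5.** *Let $X$ be any algebraic set of pure dimension $n\ge1$. Let $\Gamma$ be its section by a general linear space of codimension $n$, with homogeneous coordinate ring $S_\Gamma$ and Hilbert function $h_\Gamma$.*

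(a) *$h_\Gamma(t)\ge c_X(t)$ for all $t\ge1$, with equality for $t=1$.*

(b) *For general linear forms $x,y$, the degree 2 part of $(x,y)S_\Gamma$ has dimension exactly $c_X(2)$.*

We give three consequences. The first specializes, for varieties, to the genus bounds of Castelnuovo and Harris.

**Corollary 0.6.** *Every algebraic set $X$ of pure dimension $n\ge1$ and degree $d$ satisfies*
$$h^n(\mathcal O_X)\le\sum_{t\ge n}\binom{t-1}{n-1}\big(d-c_X(t)\big).$$

*Proof.* Let $Z$ be a general linear section of $X$ of dimension $m$, and $Z'$ a general hyperplane section of $Z$. By the restriction sequence and Serre vanishing, $h^m(\mathcal O_Z(j))$ is at most $\sum_{t>j}h^{m-1}(\mathcal O_{Z'}(t))$ if $m\ge2$, and at most $\sum_{t>j}(d-h_\Gamma(t))$ if $m=1$. Combine these inequalities with Theorem 0.5(a). ∎

**Corollary 0.7.** *In characteristic 0, let $X$ be a nondegenerate arithmetically Gorenstein algebraic set of dimension $n\ge1$, with $h$-vector $(1,h_1,\dots,h_s,1)$ and $s\ge3$. Then $h_2\ge h_1$, with equality if and only if $X$ lies on a small algebraic set of dimension $n+1$.*

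*Proof.* We have $\omega_X(n-s)\cong\mathcal O_X$, so no nonzero section of this sheaf vanishes on a component. By duality $X$ is $s$-connected. Since $h_1=e$ and $h^0(\mathcal I_X(2))=\binom{e+1}2-h_2$, Theorem 0.3 applies. ∎

Call a set of $n$-simplices *sparse* if each nonempty subset $B$ satisfies $|B|\le 2v(B)-2n-1$, where $v(B)$ is the number of vertices involved in $B$.

**Corollary 0.8.** *Let $\Delta$ be a simplicial complex of dimension $n\ge 1$ with $v$ vertices, Cohen–Macaulay over $\mathbb Q$. The graph of $\Delta$ is generically rigid in $\mathbb R^{n+1}$ if and only if $\Delta$ has a sparse set of $2v-2n-1$ facets.*

*Proof.* This is a special case of Theorem 5.1. ∎

For $n=1$ the complex is any connected graph, and the corollary is the theorem of Pollaczek-Geiringer [1927] and Laman [1970].

The paper is arranged as follows. Section 1 proves a generic form of Kneser's theorem for products of spaces of functions. Section 2 applies it to linear sections and proves Theorem 0.5. For unions of linear spaces, the two equalities in that theorem can also be derived from the theorem of Lovász [1977] on general hyperplane sections of flats. Our route to rigidity extends the use of that theorem by Lovász–Yemini [1982].

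Section 3 translates $s$-connectedness into a property of $\Gamma$, and Section 4 proves Theorem 0.3. Simplicial complexes are treated in Section 5, and equations and syzygies in Section 6.

Our method sees only the top cohomology of equidimensional sets. In particular it does not bear on the Eisenbud–Goto conjecture for smooth varieties. We do not know whether $(\dagger)$ can be dropped.

## 1. Products of spaces of functions

Let $\Gamma$ be a finite set and $k^\Gamma$ its algebra of functions. We consider only subspaces $U\subset k^\Gamma$ with no common zero, so that a general element of $U$ is a unit. We write $UM$ for the span of the products of elements of $U$ and $M$.

The stabilizer $\operatorname{Stab}U=\{c\in k^\Gamma: cU\subset U\}$ is a subalgebra. It therefore consists of the functions that are constant on the members of some partition of $\Gamma$, which we call the *blocks* of $U$. We say that $U$ is *indecomposable* if it has only one block. In general $U$ is the direct sum of its restrictions to its blocks, and these are indecomposable. Since $\operatorname{Stab}U\subset\operatorname{Stab}(UM)$, the factors of an indecomposable product are indecomposable.

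We use a standard fact about spaces of matrices (see Flanders [1962]).

**Lemma 1.1.** *Let $\varphi$ have maximal rank in a vector space $T$ of linear maps between two finite-dimensional spaces. Then $\psi(\ker\varphi)\subset\operatorname{im}\varphi$ for every $\psi\in T$.*

*Proof.* Suppose $\varphi w=0$ and $\psi w\notin\operatorname{im}\varphi$. Choose vectors $w_i$ such that the $\varphi w_i$ form a basis of $\operatorname{im}\varphi$. For general $\varepsilon\in k$, the vectors $(\varphi+\varepsilon\psi)w_i$ and $\psi w$ are independent. They all lie in the image of $\varphi+\varepsilon\psi$, which contradicts maximality. ∎

**Proposition 1.2.** *Let $(u,m)\in U\times M$ be general, and put $W=uM+mU$.*

(a) *$\operatorname{Stab}W\subset\operatorname{Stab}(UM)$.*

(b) *If $W$ is indecomposable, then $\dim W=\dim U+\dim M-1$.*

*In particular, if $UM$ is indecomposable then $\dim UM\ge\dim U+\dim M-1$.*

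The last assertion is the version of Kneser's addition theorem due to Mirandola–Zémor [2015] and Beck–Lecouvey [2017], after Hou–Leung–Xiang [2002]. The finiteness argument in (a) follows theirs. We need the more precise statement (b).

*Proof.* (a) Let $\Omega\subset U\times M$ be the open set where $\dim(uM+mU)$ is maximal. For each of the finitely many idempotents of $k^\Gamma$, the condition that it stabilize $uM+mU$ is closed on $\Omega$. So an idempotent that stabilizes the general $W$ stabilizes all these spaces, and hence their sum $UM$. Since $\operatorname{Stab}W$ is spanned by idempotents, (a) follows.

(b) The map $M\oplus U\to k^\Gamma$ given by $(a,b)\mapsto ua-mb$ depends linearly on $(u,m)$ and has image $W$. Let $(a,b)$ be in its kernel. Lemma 1.1 gives $aU+bM\subset W$. Put $c=b/u$, so that $b=cu$ and $a=cm$. Then
$$cW=bM+aU\subset W.$$
Thus $c$ is constant, and the kernel is the line spanned by $(m,u)$. ∎

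## 2. Basic properties of general linear sections

Let $X\subset\mathbb P^r$ be an algebraic set of pure dimension $n\ge1$ and degree $d$. Write $S$ for the polynomial ring of $\mathbb P^r$ and $S_X=S/I_X$. Choose general linear forms
$$\theta=(x_1,\dots,x_n,x,y),$$
and put $X^{(i)}=X\cap V(x_1,\dots,x_i)$ and $\Gamma=X^{(n)}$.

By Bertini's theorems (Flenner–O'Carroll–Vogel [1999, §3.4]) each $X^{(i)}$ is reduced, and for $i<n$ its components are the sections of the components of $X$. All the conditions we impose are constructible. We may therefore regard the forms as chosen one after another, each general given its predecessors and general for every part of $X$.

Fix homogeneous coordinates for each point of $\Gamma$, and let $V\subset k^\Gamma$ be the image of the linear forms. Then $\dim V^t=h_\Gamma(t)$. For a nonempty part $Z$, let $V_Z$ be the restriction of $V$ to $\Gamma_Z=\Gamma\cap Z$. Clearly $\dim V_Z\le e(Z)+1$.

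**Lemma 2.1.** *Suppose that $V$ is indecomposable, or that $X^{(i)}$ is connected for all $i<n$. Then, for each $i$, the linear forms vanishing on $X^{(i)}$ are spanned by $x_1,\dots,x_i$ and those vanishing on $X$. In particular $\dim V=e(X)+1$.*

*Proof.* Put $Z=X^{(i-1)}$ and $h=x_i$. Let $L\subset H^0(\mathcal O_Z(1))$ be the image of the linear forms, and let $O=H^0(\mathcal O_Z)$ be the space of locally constant functions. An element of $L$ that vanishes on $X^{(i)}$ has the form $ch$ with $c\in O$. It suffices to show that $c$ is constant, which is clear if $Z$ is connected.

Multiplication by $\ell\in L$ gives a map $O\to H^0(\mathcal O_Z(1))/L$. This map has maximal rank for $\ell=h$, and $c$ is then in its kernel. Lemma 1.1 gives $cL\subset L+hO$, and restricting to $\Gamma$ we get $cV\subset V$. If $V$ is indecomposable, then $c$ is constant on $\Gamma$. Since $\Gamma$ meets every component of $Z$, it is constant on $Z$. ∎

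The next lemma is what remains of uniform position.

**Lemma 2.2.** *Let $W$ be either $V^t$ or $xV+yV$. Each block of $W$ with more than one point has the form $\Gamma_Z$ for a part $Z$ of $X$.*

*Proof.* Let $T$ be the space of all tuples $\theta$, and let $Z_1,Z_2$ be irreducible components of $X$, possibly equal. Consider the triples $(p,q,\theta)$ such that $p\in Z_1$ and $q\in Z_2$ are distinct and $x_1,\dots,x_n$ vanish at both. They form a vector bundle over an irreducible base, with total space of dimension $\dim T$.

The condition that $p$ and $q$ lie in the same block is constructible. So it holds on a dense open subset of this total space, or fails on one. The complement of that open subset does not dominate $T$. Hence, for general $\theta$, whether two distinct points of $\Gamma$ share a block depends only on the components that contain them. A block containing $p\in Z_1$ and another point therefore contains all of $\Gamma_{Z_1}$. ∎

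*Proof of Theorem 0.5.* Let $W$ be $V^t$ or $xV+yV$. By Lemma 2.2, its blocks with more than one point are $\Gamma_{X_1},\dots,\Gamma_{X_m}$ for certain parts $X_i$. If $X_0$ is the union of the remaining components, then
$$\dim W=\deg X_0+\sum_{i=1}^m\dim W|_{\Gamma_{X_i}}.$$
Each restriction $W|_{\Gamma_{X_i}}$ is indecomposable, and its stabilizer contains that of $V_{X_i}$. So $\dim V_{X_i}=e(X_i)+1$ by Lemma 2.1.

If $W=V^t$, then $V_{X_i}^j$ is indecomposable for $j\le t$. Repeated use of Proposition 1.2 gives $\dim V_{X_i}^t\ge t\,e(X_i)+1$, and so $h_\Gamma(t)\ge c_X(t)$. If $W=xV+yV$, Proposition 1.2(b) gives $\dim W|_{\Gamma_{X_i}}=2e(X_i)+1$, and so $\dim W\ge c_X(2)$.

For the opposite inequalities, take any distribution of the components among parts $X_0,\dots,X_m$. A subspace of $k^\Gamma$ embeds in the direct sum of its restrictions to the $\Gamma_{X_i}$. The restriction to $\Gamma_{X_0}$ has dimension at most $\deg X_0$, and for $i\ge1$ we have
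$$\dim V_{X_i}\le e(X_i)+1,\qquad \dim(xV_{X_i}+yV_{X_i})\le 2\dim V_{X_i}-1.$$
Hence $\dim V\le c_X(1)$ and $\dim(xV+yV)\le c_X(2)$. ∎

To pass from $\Gamma$ back to $X$, suppose that $X$ is nondegenerate of codimension $e\ge1$, and set
$$f(X)=\dim_k\big(I_X\cap(\theta)\big)_2 .$$
This is the number of independent quadrics containing both $X$ and a general $(e-2)$-plane.

**Proposition 2.3.** *Under either hypothesis of Lemma 2.1,*
$$f(X)\le 2e+1-c_X(2).$$
*If $H^i(\mathcal I_X(t))=0$ whenever $1\le i\le n$ and $i+t\le2$, then the second hypothesis holds and the inequality is an equality.*

*Proof.* Let $\bar S=S/(x_1,\dots,x_n)$, and let $\bar I\subset\bar S$ be the ideal of $\Gamma$. We claim that the restriction map $\rho:(I_X)_2\to\bar I_2$ is injective. Suppose $q=\sum_{j\le i}x_ja_j$ is a quadric in $I_X$. Then $a_i$ vanishes on $X^{(i-1)}$, so $q\in(x_1,\dots,x_{i-1})$ by Lemma 2.1. Descending on $i$ gives $q=0$.

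A quadric $q\in I_X$ lies in $(\theta)$ exactly when $\rho(q)\in(x,y)$. The degree 2 part of $(x,y)\bar S$ has dimension $2e+1$. By Theorem 0.5(b), its intersection with $\bar I$ has dimension $2e+1-c_X(2)$. This proves the inequality, with equality when $\rho$ is surjective.

The sequences
$$0\to\mathcal I_X(t-1)\to\mathcal I_X(t)\to\mathcal I_{X\cap H,H}(t)\to0$$
show that the vanishing hypothesis passes to general hyperplane sections. So for $i<n$ the ideal sheaf of $X^{(i)}$ has no $H^1$ in twists $0$ and $1$. The first vanishing says that $X^{(i)}$ is connected. The second says that quadrics lift from $X^{(i+1)}$ to $X^{(i)}$, so $\rho$ is surjective. ∎

## 3. $s$-connected algebraic sets

We first reduce the study of $s$-connectedness to curves.

**Lemma 3.1.** *If $X$ is $s$-connected of dimension $n\ge2$, then its general hyperplane section is $s$-connected.*

*Proof.* Put $e=r-n$ and $\omega_X=\mathcal Ext^e(\mathcal O_X,\omega_{\mathbb P^r})$. Given a splitting, let $D=X'\cap X''$, which has dimension at most $n-1$. Dualizing
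$$0\to\mathcal O_X\to\mathcal O_{X'}\oplus\mathcal O_{X''}\to\mathcal O_D\to0\tag{1}$$
gives an exact sequence
$$0\to\omega_{X'}\oplus\omega_{X''}\to\omega_X\to\mathcal E:=\mathcal Ext^{e+1}(\mathcal O_D,\omega_{\mathbb P^r}).\tag{2}$$
By Serre duality, $X$ is $s$-connected if and only if $H^0(\omega_X(n-s))$ is nonzero and, for every splitting, has nonzero image in $H^0(\mathcal E(n-s))$.

A general hyperplane $H$ avoids the associated points of the sheaves in (1) and of all their $\mathcal Ext$ sheaves into $\omega_{\mathbb P^r}$. By adjunction, twisting (2) by $\mathcal O(1)$ and restricting to $H$ gives the corresponding sequence for $X\cap H$. Every splitting of $X\cap H$ arises from one of $X$.

The sheaf $\omega_X$ has pure dimension $n$, and $\mathcal E$ is zero or of pure dimension $n-1\ge1$. It remains to note that a nonzero section of a sheaf $\mathcal F$ of pure positive dimension stays nonzero on a general $H$. Indeed, if $\mathcal G$ is the subsheaf it generates and $H$ avoids the associated points of $\mathcal F/\mathcal G$, then $0\ne\mathcal G|_H\subset\mathcal F|_H$. ∎

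The next argument is in the spirit of the converse to Abel's theorem (Griffiths [1976]): a decomposition seen on every general section comes from the curve.

**Proposition 3.2.** *If $X$ is $s$-connected and satisfies $(\dagger)$, then $V^s$ is an indecomposable proper subspace of $k^\Gamma$. Moreover, for the curve $C=X^{(n-1)}$, the map $H^0(\mathcal O_C(s))\to k^\Gamma$ is not surjective.*

*Proof.* By Lemma 3.1, $C$ is $s$-connected. If $H^0(\mathcal O_C(t))\to k^\Gamma$ were onto for $t=s$, it would be onto for all $t\ge s$. Then $H^1(\mathcal O_C(s-1))$ would embed in $H^1(\mathcal O_C(t))$ for all large $t$, and so would vanish. This proves the last assertion and shows that $V^s\ne k^\Gamma$.

In particular, some block of $V^s$ has more than one point. Suppose that $V^s$ is decomposable. By Lemma 2.2 there is then a splitting $C=C'\cup C''$ such that
$$V^s=V_{C'}^s\oplus V_{C''}^s$$
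for the section of $C$ by a general linear form $h$. Let $D=C'\cap C''$, and let $E$ be the image of
$$H^0(\mathcal O_{C'}(s-1))\oplus H^0(\mathcal O_{C''}(s-1))\longrightarrow H^0(\mathcal O_D(s-1)).$$
We shall show that this map is onto. By the cohomology sequence of (1), that contradicts the $s$-connectedness of $C$.

Let $g$ be a form of degree $s$. Some form $g'$ of degree $s$ agrees with $g$ on $\Gamma_{C'}$ and vanishes on $\Gamma_{C''}$. Then $(g-g')/h$ is regular on $C'$ and $g'/h$ is regular on $C''$. Adding their restrictions to $D$ shows that $g/h\in E$.

Trivialize $\mathcal O_D(1)$ by a fixed linear form $h_0$ with no zero on $D$, and take $g=h_0^s$. Let $L\subset H^0(\mathcal O_D)$ be the image of the linear forms, so that $1\in L$. We have shown that $u^{-1}\in E$ for general $u\in L$. As this condition is closed, it holds for every unit $u\in L$.

Let $\lambda$ be a functional vanishing on $E$, and let $w\in L$. The rational function $\lambda((1-\varepsilon w)^{-1})$ of $\varepsilon$ is identically zero. Expanding at $\varepsilon=0$ gives $\lambda(w^j)=0$ for all $j$. Thus $E$ contains all powers of elements of $L$.

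In characteristic 0 these powers span the algebra generated by $L$, which is $H^0(\mathcal O_D)$. In the other case of $(\dagger)$, the scheme $D$ is a general linear section of a reduced scheme, and so is reduced. A general $w\in L$ then separates the points of $D$, and its powers span $H^0(\mathcal O_D)$. ∎

## 4. Proof of Theorem 0.3

We prove the two inequalities, then the equivalence of (a), (b) and (c), and finally the statement about $d=se+2$.

*The inequalities.* By Proposition 3.2, $V^t$ is indecomposable for $1\le t\le s$. Lemma 2.1 gives $\dim V=e+1$, and Proposition 1.2 gives
$$h_\Gamma(t)\ge h_\Gamma(t-1)+e\qquad(1\le t\le s).\tag{3}$$
Since $V^s\neq k^\Gamma$, we get $d>h_\Gamma(s)\ge se+1$. In particular $X$ is not linear, so $e\ge1$.

Because $V^2$ is indecomposable, Proposition 1.2 shows that $xV+yV$ has dimension $2e+1$. By Theorem 0.5(b) and Proposition 2.3,
$$\big(I_X\cap(\theta)\big)_2=0.\tag{4}$$
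Complete $\theta$ to a system of coordinates by forms $z=(z_1,\dots,z_{e-1})$. By (4), $(I_X)_2$ embeds in $(S/(\theta))_2=k[z]_2$, which has dimension $\binom e2$.

We shall also need a bound in higher degrees. The ring $S_{X^{(i)}}$ is a quotient of $S_{X^{(i-1)}}/(x_i)$, and $x_i$ is a nonzerodivisor on $S_{X^{(i-1)}}$. So the Hilbert series of $S_X$ is coefficientwise at least $(1-T)^{-n}\sum_t h_\Gamma(t)T^t$. The Hilbert series of $S/(z)^2$ is $(1-T)^{-n}\sum_t(te+1)T^t$. Hence (3) gives
$$\dim(S_X)_t\ge\dim\big(S/(z)^2\big)_t\qquad(t\le s).\tag{5}$$

*Proof of* (c) ⇒ (b) ⇒ (a). The first implication is contained in Theorem 0.1. For the second, let $Z\supset X$ be small of dimension $n+1$. By Theorem 0.1 the module $S_Z$ has regularity at most 1, and factoring out a general linear form does not increase regularity. So for general $\theta$ the Artinian ring $S_Z/(\theta)$ vanishes in degree 2. Thus $Z$, and with it $X$, lies on at least $\binom e2$ independent quadrics.

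*Proof of* (a) ⇒ (c). Let $J$ be the ideal generated by $(I_X)_2$. Use the reverse lexicographic order in which the variables $\theta$ come last. By (a) and (4), the initial monomials of $J$ in degree 2 are exactly the $z_iz_j$. Since $J\subset I_X$ and $s\ge3$, inequality (5) shows that $\operatorname{in}(J)$ and $(z)^2$ also agree in degree 3. The syzygies of $(z)^2$ are generated in degree 3, so Buchberger's criterion gives
$$\operatorname{in}(J)=(z)^2 .$$
Betti numbers can only increase on passing to an initial ideal. Therefore $J$ is the ideal of an arithmetically Cohen–Macaulay, 2-regular scheme $Y$ of dimension $n+1$ and degree $e$.

We must show that $Y$ is reduced, even along components that contain no component of $X$. By Theorem 0.1, $Y_{\rm red}$ is 2-regular. It contains the nondegenerate set $X$, so its ideal is generated by quadrics that vanish on $X$. These quadrics lie in $J$, and so $Y=Y_{\rm red}$.

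By Theorem 0.1 again, $Y$ is the union of a linearly joined sequence $Y_1,\dots,Y_m$ of varieties of minimal degree, its irreducible components. They all have dimension $n+1$. For $i>1$ let $l_i\le n$ be the dimension of the linear space in which $Y_i$ meets its predecessors, with $l_i=-1$ if this is empty. The span of $Y_i$ has dimension $n+\deg Y_i$, so
$$n+e=r=\sum_{i=1}^m(n+\deg Y_i)-\sum_{i=2}^m l_i=mn+e-\sum_{i=2}^m l_i .$$
Hence every $l_i$ equals $n$.

*The case $d=se+2$.* Here we assume only $s\ge2$. If $X$ has the stated $h$-vector, then $d=se+2$. If it is also arithmetically Cohen–Macaulay, it lies on $\binom{e+1}2-e=\binom e2$ independent quadrics.

Conversely, suppose $d=se+2$. By (3), $h_\Gamma(t)=te+1$ for $t\le s$. The function $h_\Gamma$ increases strictly until it reaches $d$, so $h_\Gamma(t)=d$ for $t>s$. The hyperplane $V^s\subset k^\Gamma$ is the kernel of a functional $\lambda$. Every coordinate of $\lambda$ is nonzero, because $V^s$ is indecomposable. Thus $\Gamma$ has the Cayley–Bacharach property and the symmetric $h$-vector $(1,e,\dots,e,1)$. By Davis–Geramita–Orecchia [1985], these two properties make it arithmetically Gorenstein.

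It remains to show that $X$ is arithmetically Cohen–Macaulay. Let $C=X^{(n-1)}$, and let $U_t\supset V^t$ be the image of $H^0(\mathcal O_C(t))$ in $k^\Gamma$. Proposition 3.2 gives $U_s=V^s$. For $0\le t\le s$, it follows that $U_t$ is orthogonal to $V^{s-t}$ under the perfect pairing $(a,b)\mapsto\lambda(ab)$. Hence
$$\dim U_t\le d-\big((s-t)e+1\big)=te+1 .$$
So $U_t=V^t$ for every $t\ge0$. By induction on $t$ we get $H^0(\mathcal O_C(t))=(S_C)_t$, that is, $C$ is arithmetically Cohen–Macaulay.

Now let $Z=X^{(i)}$ with $i\le n-2$, and suppose that $X^{(i+1)}$ is arithmetically Cohen–Macaulay. Then all the maps $H^1(\mathcal I_Z(t-1))\to H^1(\mathcal I_Z(t))$ are surjective. Since $Z$ is reduced and has no isolated points, these groups vanish for $t<0$, and hence for all $t$. Thus $S_{X^{(i+1)}}=S_Z/(x_{i+1})$, and $S_Z$ is Cohen–Macaulay. Descending induction on $i$ completes the proof. ∎

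## 5. Coordinate subspace arrangements

Let $\Delta$ be a pure simplicial complex of dimension $n\ge1$ on $v$ vertices, and let $X_\Delta\subset\mathbb P^{v-1}$ be the corresponding union of coordinate subspaces. Its degree is the number of facets, its codimension is $e=v-n-1$, and its quadrics are spanned by the monomials given by the non-edges.

Place the vertices at generic points $q_u\in\mathbb R^{n+1}$. An *infinitesimal motion* is a family of vectors $m_u$ with $\langle q_u-q_w,m_u-m_w\rangle=0$ for each edge $uw$. The number of *degrees of freedom* is the dimension of the space of these motions, modulo those induced by Euclidean motions. The graph is *generically rigid* if this number is zero.

**Theorem 5.1.** *Suppose that all vertex links of $\Delta$ are Cohen–Macaulay over $\mathbb Q$, and that $\tilde H^i(\Delta;\mathbb Q)=0$ for $i\le\min(1,n-1)$. Then the graph of $\Delta$ has exactly*
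$$2v-2n-1-\max\{|F|: F\text{ a sparse set of facets}\}$$
*degrees of freedom in $\mathbb R^{n+1}$.*

Besides Cohen–Macaulay complexes, this covers all simply connected triangulated manifolds with boundary.

*Proof.* The case of a simplex is trivial, so assume $e\ge1$. Take $k=\mathbb C$, and write $t_u$ for the variable of the vertex $u$. We first recall the dictionary of Lee [1994].

After rescaling the variables, we may assume that the coefficients of $t_u$ in the $n+2$ general forms $\theta_i$ make up the vector $p_u=(1,q_u)$. An $(n+2)$-tuple of linear forms $a_i$ is likewise given by vectors $\alpha_u$. The quadric $\sum\theta_ia_i$ vanishes on $X_\Delta$ exactly when
$$\langle p_u,\alpha_u\rangle=0\ \text{ for each vertex }u,\qquad \langle p_u,\alpha_w\rangle+\langle p_w,\alpha_u\rangle=0\ \text{ for each edge }uw .$$
The first condition says that $\alpha_u=(-\langle q_u,m_u\rangle,m_u)$ for some $m_u$. The second then says that $(m_u)$ is a complex infinitesimal motion. The tuples with $\sum\theta_ia_i=0$ in $S$ are the Koszul relations. They form a space of dimension $\binom{n+2}2$, as do the Euclidean motions. So the number of degrees of freedom is $f(X_\Delta)$.

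Hochster's formula (Bruns–Herzog [1998, Theorem 5.3.8]) describes $H^i(\mathcal I_{X_\Delta}(t))$ for $1\le i\le n$. It is zero for $t>0$, and equals $\tilde H^{i-1}(\Delta)$ for $t=0$. For $t<0$ it is a sum of groups $\tilde H^{i-|\sigma|-1}(\operatorname{lk}\sigma)$, for nonempty faces $\sigma$. Our hypotheses therefore give the vanishing required in Proposition 2.3, and
$$f(X_\Delta)=2v-2n-1-c_{X_\Delta}(2).$$

For a nonempty set $B$ of facets put $g(B)=2v(B)-2n-1$. A single facet has $g=1$, so $c_{X_\Delta}(2)$ is the minimum of $\sum g(B_i)$ over all partitions of the facets. The function $g$ is nondecreasing and submodular on intersecting pairs. By the theorem of Edmonds [1970] on such functions, the sparse sets are the independent sets of a matroid whose rank is this minimum. ∎

**Remark 5.2.** The hypothesis on $H^1$ is needed. The boundary of an octahedron with two opposite facets removed has a generically rigid graph in $\mathbb R^3$, but only $6<2v-5$ facets.

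To recover the Lower Bound Theorem, call $\Delta$ a *minimal cycle* over $k$ if $H_n(\Delta;k)\ne0$ while $H_n$ vanishes on every proper subcomplex. Since $H^n(\mathcal O_{X_\Delta})=H^n(\Delta;k)$, the set $X_\Delta$ is then $n$-connected. For $n\ge2$, Theorem 0.3 says that $\Delta$ has at least $n(v-n-1)+2$ facets and at least $(n+1)v-\binom{n+2}2$ edges. Equation (4) is the algebraic form of Fogelsanger's rigidity theorem.

Suppose that $n\ge3$ and that the number of edges is minimal. The set $Y$ of Theorem 0.3(c) is then defined by monomials, so its components are coordinate $(n+1)$-planes. The last of them supplies a vertex $u$ with exactly $n+1$ neighbors, forming a set $\sigma$. The link of $u$ carries an $(n-1)$-cycle, so it is $\partial\sigma$.

If $\sigma\in\Delta$, minimality shows that $\Delta$ is the boundary of a simplex. Otherwise, replacing the star of $u$ by $\sigma$ gives a minimal cycle with one vertex and $n+1$ edges fewer. By induction, $\Delta$ is a stacked sphere.

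## 6. Equations and syzygies

The bound on quadrics extends to the whole linear strand. For normal pseudomanifolds, bounds of this kind were proved by Murai [2015].

**Theorem 6.1.** *Let $X$ be as in Theorem 0.3.*

(a) *For every $p\ge1$,*
$$\dim\operatorname{Tor}_p^S(S_X,k)_{p+1}\le p\binom e{p+1}.$$
*If $s\ge3$ and $1\le p\le e-1$, equality holds if and only if $X$ lies on a small algebraic set of dimension $n+1$.*

(b) *If $s\ge3$ and $d=se+2$, then $I_X/I_Y\cong\omega_{S_Y}(n-s)$, where $Y$ is the set of Theorem 0.3(c). For $e\geq 2$, the ideal $I_X$ is thus generated by $\binom e2$ quadrics and $e-1$ forms of degree $s+1$.*

*Proof.* (a) For a space of quadrics $Q$, let $K_p(Q)$ be the kernel of the Koszul map
$$\wedge^{p-1}S_1\otimes Q\to\wedge^{p-2}S_1\otimes S_3 .$$
If an ideal $I$ contains no linear form, then $\operatorname{Tor}_p(S/I,k)_{p+1}=K_p(I_2)$. Take $Q=\operatorname{in}(I_X)_2$, for the order used in Section 4. By (4) we have $Q\subset k[z]_2$, and so
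$$\dim K_p((I_X)_2)\le\dim K_p(Q)\le\dim K_p(k[z]_2)=p\binom e{p+1}.$$

Suppose that equality holds for some $p\le e-1$. Given $i$ and $j$, choose distinct indices $j_1=j,j_2,\dots,j_p$. The Koszul boundary of $z_{j_1}\wedge\dots\wedge z_{j_p}\otimes z_i$ lies in $K_p(k[z]_2)=K_p(Q)$, which forces $z_iz_j\in Q$. Thus condition (a) of Theorem 0.3 holds. Conversely, under that condition $(I_X)_2$ generates an ideal with a linear resolution and the Hilbert function of $(z)^2$. That ideal has the Betti numbers of $(z)^2$.

(b) Put $R=S_Y$ and $\mathfrak a=I_X/I_Y$. The rings $R$ and $S_X$ are Cohen–Macaulay of dimensions $n+2$ and $n+1$. So $\mathfrak a$ and its dual $M=\operatorname{Hom}_R(\mathfrak a,\omega_R)$ are maximal Cohen–Macaulay $R$-modules of multiplicity $e$. Like $R$, they are free of rank $e$ over $k[\theta]$. Dualizing $0\to\mathfrak a\to R\to S_X\to0$ gives a surjection
$$M\longrightarrow\omega_{S_X}\cong S_X(s-n).$$
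Modulo $\theta$ both sides have length $e$, so $M/\theta M$ is cyclic. By Nakayama's lemma $M$ is a quotient of $R(s-n)$, and comparing ranks gives $M\cong R(s-n)$. Dualizing again gives $\mathfrak a\cong\omega_R(n-s)$.

Finally, $R/\theta R=k[z]/(z)^2$. So for $e\ge2$ the module $\omega_R$ is generated by $e-1$ elements of degree $n+1$, which gives the last assertion. ∎
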